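\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\ad}{\mathrm{ad}}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\title{Global rigidity of boundary actions of hyperbolic groups preserving a geometric structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a hyperbolic group whose boundary is a closed manifold of dimension at least $2$, on which it acts faithfully by an expanding $C^\infty$ action.
We prove that if $\Gamma$ preserves a contact structure, or any other nontrivial smooth geometric structure of algebraic type, then $\Gamma$ is a cocompact lattice of rank one and the action is smoothly conjugate to the standard one.
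The structure need not be rigid, and no pinching condition or invariant measure is assumed.
\end{abstract}

\section{Introduction}
Let $M$ be a closed connected manifold and $\Diff(M)$ its group of $C^\infty$ diffeomorphisms.
A subgroup $\Gamma\subset\Diff(M)$ is a \textit{uniform convergence group} if it acts properly discontinuously and cocompactly on the space of triples of distinct points.
By a theorem of Bowditch \cite{Bowditch}, this means that $\Gamma$ is hyperbolic and $M$ is equivariantly homeomorphic to $\partial\Gamma$.
Following Sullivan \cite{Sullivan}, we call $\Gamma$ \textit{expanding} if for every $x\in M$ there is $g\in\Gamma$ with $\|(Dg_x)^{-1}\|<1$.
This holds as soon as the homeomorphism $\partial\Gamma\to M$ is H\"older continuous (Lemma \ref{holder}).
The basic examples are the cocompact lattices of $\Isom(X)$ acting on $\partial X$, where $X$ is a real, complex or quaternionic hyperbolic space or the Cayley hyperbolic plane.
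We say that $\Gamma$ is \textit{standard} if it is $C^\infty$-conjugate to one of these.

The model for a rigidity theorem in this setting is due to Ghys \cite{Ghys}: a smooth action of a closed surface group on the circle which is topologically conjugate to a Fuchsian action is smoothly conjugate to a Fuchsian action.
This result is global, and it assumes no invariant volume.

Most work on higher-dimensional analogues concerns perturbations.
Sullivan \cite{Sullivan} proved topological stability.
Smooth local rigidity for lattices of rank one was studied by Yue \cite{Yue} and Kanai \cite{Kanai}; see the discussion in \cite{Asaoka2}.
In higher rank it was proved in \cite{KS,BRHW}.
Asaoka \cite{Asaoka} and Okada \cite{Okada,Okada2} obtained local analogues of Ghys's theorem for certain solvable subgroups of $\Isom(X)$, whose global fixed point reduces the problem to one about formal transformations.
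Global results are known under strong hypotheses.
One is uniform quasiconformality \cite{Tukia}, which excludes all but the real hyperbolic spaces.
Another is an invariant smooth symplectic form on the space of pairs of distinct points, which is the setting of the classification of contact Anosov flows with smooth bundles by Benoist--Foulon--Labourie \cite{BFL}.

We prove a global theorem which covers all types of $X$ and does not assume that $\Gamma$ is a lattice.
Let $F^k\to M$ be the bundle of frames of order $k$, with structure group $\D^k$.
As in Gromov \cite{Gromov}, a \textit{geometric structure} is a smooth equivariant map from $F^k$ to a smooth real algebraic variety with an algebraic action of $\D^k$.
We call it \textit{trivial} if it is preserved by every diffeomorphism isotopic to the identity.
Contact structures, distributions other than $0$ and $TM$, almost complex structures, and conformal or projective structures are nontrivial geometric structures.
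We do not require rigidity in the sense of Gromov.
Write $\gamma^+$ and $\gamma^-$ for the attracting and repelling fixed points of an element $\gamma$ of infinite order.

\begin{thm}\label{main}
Let $\Gamma\subset\Diff(M)$ be an expanding uniform convergence group, where $\dim M\geq2$.
The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is standard.
\item $\Gamma$ preserves a nontrivial geometric structure.
\item $|\det D\gamma_{\gamma^+}|\,|\det D\gamma_{\gamma^-}|=1$ for every $\gamma\in\Gamma$ of infinite order.
\end{enumerate}
\end{thm}

When (iii) holds we say that $\Gamma$ has \textit{symmetric multipliers}.
This is the case if $\Gamma$ preserves a continuous volume on the space of pairs of distinct points, a condition studied on the circle by Monclair \cite{Monclair}.

The circle is the contact manifold of dimension one, so the second statement of the next corollary is a higher-dimensional form of Ghys's theorem.

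\begin{cor}\label{cordist}
Let $\Gamma$ be as in Theorem \ref{main}.
If $\Gamma$ preserves a smooth distribution $E\neq0,TM$, then $\Gamma$ is standard, $X$ is not a real hyperbolic space, and $E$ is the horizontal distribution of $\partial X$.
In particular, if $\Gamma$ preserves a contact structure, then $M$ is the standard contact sphere $S^{2m+1}$ and $\Gamma$ is a cocompact lattice of $\Isom(\mathbb{H}^{m+1}_{\mathbb{C}})$.
\end{cor}

\begin{cor}\label{corconj}
Let $\Gamma$ be a cocompact lattice of $\Isom(X)$, where $\dim X\geq3$.
Let $h:\partial X\to M$ be a H\"older continuous homeomorphism which conjugates $\Gamma$ to a group of $C^\infty$ diffeomorphisms preserving a nontrivial geometric structure.
Then $h$ is a $C^\infty$ diffeomorphism.
\end{cor}

We do not know whether every expanding uniform convergence group is standard, nor whether expansion is automatic.
By Theorem \ref{main}, a nonstandard expanding example could preserve no nontrivial geometric structure of any order.

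The proof has three steps.
First we attach to $\Gamma$ a transitive Lie algebra $L$ of formal vector fields.
It is a smooth version of the algebraic hull of Zimmer \cite{Zimmer}, obtained by the stratification argument of \cite{Gromov}.
The convergence property makes $L$ primitive, and Cartan's classification then shows that $\Gamma$ is standard unless $L$ consists of all vector fields or of all contact vector fields.
Next we show that symmetric multipliers exclude these two algebras.
For this we recover a cross ratio from the multipliers, following Otal \cite{Otal}, and find polynomial relations among its jets.
Polynomial relations among jets and Cartan's theory are also used, for Riemannian geodesic flows, in the recent preprint \cite{OpenAI}.
Finally we prove that contact actions have symmetric multipliers.

The main difficulty lies in the last step, since nothing in the hypotheses relates the derivatives of $\gamma$ at its two fixed points.
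On the circle, Ghys obtains such a relation from an invariant projective structure.
We construct curves that play the role of the chains of $\partial\mathbb{H}^{m+1}_{\mathbb{C}}$, and prove that they close up smoothly with their projective parameters.
A volume estimate shows that this family of curves is small, and a degree argument then forces some of them to coincide.
The contact condition makes the estimate independent of the individual Lyapunov exponents, which is why no pinching is needed.
Hausdorff measure is compared with topological dimension in a similar spirit by Bonk--Kleiner \cite{BK}.

Section \ref{conv} contains the contraction estimates and a criterion for a group to be standard.
In Section \ref{coc} we normalize smooth cocycles on the complement of a point, and in Section \ref{jets} we construct $L$.
Section \ref{rig} reduces Theorem \ref{main} to two propositions, which are proved in Sections \ref{sym} and \ref{cont}.

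\section{Expanding convergence groups}\label{conv}
\subsection{The action on the boundary}
Throughout, $\Gamma\subset\Diff(M)$ is a uniform convergence group and $n=\dim M\geq2$.
We fix a Riemannian metric on $M$ and measure derivatives in a fixed finite atlas.
The notation $a\lesssim b$ means $a=O(b)$.

We identify $M$ with $\partial\Gamma$ and use the following standard facts \cite{GromovHyp,GH}.
The action is minimal, and subgroups of finite index are again uniform convergence groups.
The pairs $(\gamma^+,\gamma^-)$ are dense in $M\times M$.
If $g_i\to p\in M$ and $g_i^{-1}\to y\in M$ in the compactification $\Gamma\cup M$, then the maps $g_i$ converge to $p$ locally uniformly on $M\setminus\{y\}$.

Fix a finite symmetric generating set.
Let $|g|$ be the word length and $(\cdot|\cdot)_p$ the Gromov product based at $p$; we omit $p$ when $p=1$.
For $x\in M$ and $a\in\Gamma$ put $(x|a)=\limsup_{z\to x}(z|a)$.
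Define
\[
K_R(g)=\{x\in M\mid (x|g^{-1})\leq R\},
\]
and let $S(g)\subset M$ be the set of endpoints of geodesic rays from $1$ through $g^{-1}$.
We will see that $g$ contracts $K_R(g)$ and expands $S(g)$.
For each $N$ the sets $S(g)$ with $|g|=N$ cover $M$.

If $g=s_N\cdots s_1$ is a geodesic word and $g_j=s_j\cdots s_1$, then
\begin{equation}\label{prefix}
x\in K_R(g)\ \Longrightarrow\ x\in K_R(g_j)\text{ and } g_jx\in K_R(gg_j^{-1}).
\end{equation}
Indeed, $(z|a)=(z|p)+(z|a)_p$ whenever $p$ lies on a geodesic from $1$ to $a$.

\begin{lem}\label{shadow}
\begin{enumerate}
\item There is $r_0>0$ such that, for all $r,\epsilon>0$, there are $R$ and $N_0$ with the following property.
If $|g|\geq N_0$, $y\in S(g)$ and $\Omega=\{z\mid d(z,y)\geq r\}$, then $\Omega\subset K_R(g)$, the sets $S(g)$ and $g\Omega$ have diameter less than $\epsilon$, and $d(g\Omega,gS(g))\geq r_0$.
\item For each $R$, the multiplicity of the family $\{gK_R(g)\}_{|g|=N}$ is bounded independently of $N$.
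\end{enumerate}
\end{lem}
\begin{proof}
The pairs of endpoints of bi-infinite geodesics through $1$ form a compact set disjoint from the diagonal.
Let $2r_0>0$ be a lower bound for their distances.
Suppose $g_i\to p\in M$, $y_i\in S(g_i)$ and $y_i\to y$.
Then $g_i^{-1}\to y$ and $S(g_i)$ shrinks to $y$.
If $z_i\to z\neq y$, then $(z_i|g_i^{-1})$ is bounded and $g_iz_i\to p$.
A point of $g_iS(g_i)$ is the end of a ray from $g_i$ through $1$, so any limit of such points is joined to $p$ by a geodesic through $1$.
Now (i) follows by contradiction.

If $z\in gK_R(g)$, then $(z|1)_g\leq R$, so $g$ lies within $R+O(1)$ of a ray from $1$ to $z$.
This gives (ii).
\end{proof}

\subsection{Contraction estimates}
\begin{lem}\label{contraction}
If $\Gamma$ is expanding, there is $\kappa>0$ such that, for all $R$ and $k\geq1$,
\[
\|D^kg_x\|\lesssim e^{-\kappa|g|}\qquad(g\in\Gamma,\ x\in K_R(g)).
\]
The implied constant depends on $R$ and $k$.
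\end{lem}
\begin{proof}
By compactness there are a finite set $F\subset\Gamma$, a small $r>0$ and $\nu<1$ such that, for every $z$, some $h\in F$ satisfies $\|Dh^{-1}\|\leq\nu$ on the ball $B(hz,r)$.
Iterating, we find for each $z$ elements $h_0=1,h_1,\dots$ with $h_{j+1}h_j^{-1}\in F$ and $\|Dh_j^{-1}\|\leq\nu^j$ on $B(h_jz,r)$.

The products $(h_jz|h_j)$ are bounded uniformly in $z$ and $j$.
Otherwise, along some sequence of pairs $(z,j)$ with $j\to\infty$, both $h_jz$ and $h_j$ converge to one point $w$, and $h_j^{-1}$ converges to a constant uniformly off $B(w,r/4)$.
The diameter of $h_j^{-1}B(w,r/2)$ also tends to $0$.
Then the diameter of $h_j^{-1}M$ tends to $0$, which is absurd.

Thus the elements $h_j^{-1}$ stay uniformly close to a ray from $1$ to $z$.
They move by bounded steps and leave every finite set, so every point of the ray is uniformly close to one of them.
Given $x\in K_R(g)$, apply this to $z=gx$.
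Since $g$ is close to the ray, $g=h_j^{-1}u$ for some $j$ and some $u$ whose length is bounded in terms of $R$.
As $|h_j|=O(j)$, the case $k=1$ follows.

For $k\geq2$, write $g=s_N\cdots s_1$ as in (\ref{prefix}).
By the chain rule, $D^kg_{j+1}$ is the sum of $Ds_{j+1}\circ D^kg_j$ and of terms containing at least two derivatives of $g_j$ of orders between $1$ and $k-1$.
Induction on $k$ and (\ref{prefix}) give
\begin{equation}\label{chain}
\|D^kg_x\|\lesssim\sum_{j=0}^{N}e^{-\kappa(N-j)}e^{-2\kappa j}\lesssim e^{-\kappa N}.
\end{equation}
\end{proof}

Conversely, the estimate for $k=1$ shows that $g$ expands strongly on $S(g)$ when $|g|$ is large, because $gS(g)\subset K_R(g^{-1})$ for a fixed $R$.
So this estimate is equivalent to expansion, and subgroups of finite index in an expanding group are expanding.
It also shows that the eigenvalues of $D\gamma$ have modulus less than $1$ at $\gamma^+$ and greater than $1$ at $\gamma^-$.

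\begin{lem}\label{holder}
If the homeomorphism $\partial\Gamma\to M$ is H\"older continuous for a visual metric, then $\Gamma$ is expanding.
\end{lem}
\begin{proof}
There is $\epsilon>0$ such that $gK_R(g)$ has diameter $O(e^{-\epsilon|g|})$ for each $R$.
Put
\[
\Lambda=\sup_R\ \limsup_{|g|\to\infty}\ \frac1{|g|}\log\sup_{x\in K_R(g)}\|Dg_x\|<\infty,
\]
and let $\Lambda'>\max(\Lambda,0)$.
The computation (\ref{chain}) gives $\|D^2g\|\lesssim e^{2\Lambda'|g|}$ on each $K_R(g)$.
Given $R$, there are $r$ and $R'$ with $B(x,r)\subset K_{R'}(g)$ for all $x\in K_R(g)$.
Interpolating on this ball between the oscillation of $g$ and its second derivative, we get $\|Dg_x\|\lesssim e^{(\Lambda'-\epsilon/2)|g|}$.
Hence $\Lambda\leq\max(\Lambda,0)-\epsilon/2$, and so $\Lambda<0$.
\end{proof}

From now on $\Gamma$ is expanding.

\subsection{A criterion for the standard actions}
We call an object \textit{virtually invariant} if it is invariant under a subgroup of finite index in $\Gamma$.

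\begin{lem}\label{primitive}
The manifold $M$ is simply connected, and it has no virtually invariant smooth foliation of dimension strictly between $0$ and $n$.
\end{lem}
\begin{proof}
Let $\gamma$ have infinite order.
Any loop can be moved off $\gamma^-$, and is then mapped into a ball by a power of $\gamma$.
So $M$ is simply connected.

Suppose that $\gamma$ preserves such a foliation.
Choose a small foliation box $U$ around $\gamma^+$ such that $\gamma U\subset U$ and $\gamma$ induces an injection of the set of plaques into itself.
A leaf $\mathcal L$ which misses $\gamma^-$ meets $U$ in at most one plaque, since a path in $\mathcal L$ joining two plaques is mapped into $U$, hence into one plaque, by a power of $\gamma$.
The same holds for each $\gamma^j\mathcal L$.
As the sets $\gamma^{-j}U$ exhaust $M\setminus\{\gamma^-\}$, the leaf $\mathcal L$ is closed in $M\setminus\{\gamma^-\}$.
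By symmetry, a leaf which misses both $\gamma^+$ and $\gamma^-$ is a compact subset of $M$.
Its image under a power of $\gamma$ is then a compact plaque of $U$, which is impossible.
\end{proof}

\begin{prop}\label{criterion}
Suppose that a finite-dimensional Lie algebra $\g$ of smooth vector fields on $M$ is virtually invariant and spans every tangent space.
Then $\Gamma$ is standard.
\end{prop}
\begin{proof}
Let $\Gamma'$ be a normal subgroup of finite index preserving $\g$.
The connected Lie group generated by $\g$ is transitive on $M$.
If the radical of $\g$ is nonzero, the last nonzero term of its derived series is an abelian ideal which spans a $\Gamma'$-invariant foliation of positive dimension.
By Lemma \ref{primitive} this ideal is transitive.
Then $M$ is a torus, contrary to the same lemma.
So $\g$ is semisimple.

Let $\gamma\in\Gamma'$ have infinite order, and write the hyperbolic Jordan component of $\gamma_*\in\mathrm{Aut}(\g)$ as $\exp(\ad\,\xi)$.
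Let $\g_z$ be the isotropy algebra at $z$.
Since $\gamma_*$ contracts $\g/\g_{\gamma^+}$, the algebra $\g_{\gamma^+}$ contains the eigenspaces of $\ad\,\xi$ with nonnegative eigenvalues.
It is therefore parabolic, and $z\mapsto\g_z$ is a $\Gamma'$-equivariant finite covering of a flag manifold.
The fiber through $\gamma^+$ consists of attracting periodic points of $\gamma$, so it is a single point.
Thus $M$ is this flag manifold.

The fixed set of $\exp(\ad\,\xi)$ in $M$ is compact and $\gamma$-invariant, and $\gamma^\pm$ are isolated points of it.
Every other orbit of $\gamma$ accumulates at $\gamma^+$, so the fixed set is $\{\gamma^+,\gamma^-\}$.
Choose a maximal split abelian subalgebra containing $\xi$.
It lies in $\g_{\gamma^+}$, so all Weyl group conjugates of $\g_{\gamma^+}$ are fixed.
Since $\g_{\gamma^+}$ contains no nonzero ideal, it meets each simple factor of $\g$ in a proper parabolic subalgebra.
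In a factor of real rank $r$ such a subalgebra has at least $r+1$ Weyl group conjugates.
Hence $\g$ is simple of real rank one, $M=\partial X$, and $\Gamma'\subset\mathrm{Aut}(\g)=\Isom(X)$.
As $\Gamma'$ is proper and cocompact on triples, it is a cocompact lattice.

Finally let $g\in\Gamma$.
Since $\dim X\geq3$, Mostow rigidity \cite{Mostow} gives $g'\in\Isom(X)$ which induces the same automorphism of $\Gamma'$ as $g$.
Then $g^{-1}g'$ fixes all attracting fixed points of elements of $\Gamma'$, so $g=g'$.
\end{proof}

\section{Normalization of cocycles}\label{coc}
A \textit{smooth cocycle} is a family of functions $c(g,\cdot)\in C^\infty(M)$ with $c(gh,x)=c(g,hx)+c(h,x)$.
For example, a smooth positive density $\mu$ defines the \textit{Jacobian cocycle} by $g^*\mu=e^{c(g,\cdot)}\mu$.

\begin{prop}\label{potential}
Let $c$ be a smooth cocycle.
\begin{enumerate}
\item For each $R$, the differential $dc(g,\cdot)$ is bounded on $K_R(g)$, uniformly in $g$.
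\item As $g^{-1}\to y\in M$, the functions $c(g,\cdot)$ converge modulo constants in $C^\infty(M\setminus\{y\})$ to a function $f_y$.
All derivatives of $df_y$ at $x$ are continuous in $(x,y)$ for $x\neq y$.
\item $f_{gy}\circ g+c(g,\cdot)=f_y$ modulo constants.
\end{enumerate}
\end{prop}
\begin{proof}
In the notation of (\ref{prefix}),
\[
c(g,x)-c(g_j,x)=\sum_{i=j}^{N-1}c(s_{i+1},g_ix).
\]
By Lemma \ref{contraction}, every derivative of positive order of this sum is $O(e^{-\kappa j})$ on $K_R(g)$.
The case $j=0$ gives (i).
If $(g^{-1}|g'^{-1})\geq j$, then $g'_j=ug_j$ with $u$ in a fixed finite set.
So every derivative of positive order of $c(g,\cdot)-c(g',\cdot)$ is $O(e^{-\kappa j})$ on $K_R(g)\cap K_R(g')$.
A compact subset of $M\setminus\{y\}$ lies in $K_R(g)$, for a fixed $R$, whenever $g^{-1}$ is near $y$.
As $M\setminus\{y\}$ is connected, (ii) follows.
For (iii), let $h^{-1}\to y$ in $c(hg^{-1},gx)+c(g,x)=c(h,x)$.
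\end{proof}

\begin{lem}\label{unbounded}
For the Jacobian cocycle and $\gamma$ of infinite order, the function $u=f_{\gamma^-}-f_{\gamma^+}$ is unbounded near $\gamma^+$.
\end{lem}
\begin{proof}
Apply Proposition \ref{potential}(iii) with $g=\gamma$ and $y=\gamma^\mp$, and evaluate the constants at $\gamma^\pm$.
This gives $u\circ\gamma-u=c(\gamma,\gamma^+)-c(\gamma,\gamma^-)<0$.
\end{proof}

\section{The Lie algebra of an action}\label{jets}
\subsection{Reductions of the frame bundles}
Recall that $F^k$ consists of the $k$-jets at $0$ of local diffeomorphisms from $\R^n$ to $M$, and $\D^k$ of the $k$-jets of local diffeomorphisms of $\R^n$ fixing $0$.
By a \textit{reduction} we mean a virtually invariant smooth principal subbundle $P\subset F^k$ whose structure group $G$ is the identity component, in the usual topology, of a real algebraic subgroup of $\D^k$.
It is \textit{minimal} if it contains no other reduction.
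By dimension, every reduction contains a minimal one.

\begin{lem}\label{constant}
Let $P\subset F^k$ be a minimal reduction with group $G$, and let $\mathcal Z$ be a smooth real algebraic variety with an algebraic action of $\D^k$.
Every virtually invariant, $G$-equivariant smooth map $\psi:P\to\mathcal Z$ is constant.
\end{lem}
\begin{proof}
The orbits of $G$ are semialgebraic and locally closed, and the frontier of an orbit consists of orbits of smaller dimension.
Let $\mathcal O$ be an orbit of least dimension in $\psi(P)$.
The set of $x\in M$ with $\psi(P_x)\subset\overline{\mathcal O}$ is nonempty, closed and virtually invariant, so it is $M$.
Hence $\psi(P)=\mathcal O$, and a fiber of $\psi$ is a principal subbundle whose group is a stabilizer in $G$.
This group has finitely many components and $M$ is simply connected, so each component of the fiber is a reduction.
By minimality the fiber is $P$.
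\end{proof}

Choose a minimal reduction $P^1$ inside a component of $F^1$, and inductively a minimal reduction $P^{k+1}$ inside the preimage of $P^k$.
The projection of $P^{k+1}$ is a reduction, so it is all of $P^k$.
Let $G^k$ be the structure group of $P^k$.

Let $W_n$ be the Lie algebra of formal vector fields at $0\in\R^n$, with the negative of the usual bracket, and $J^k$ the space of their $k$-jets.
A frame $j^{k+1}_0\varphi$ identifies $J^k$ with the tangent space of $F^k$ at $j^k_0\varphi$, by
\[
j^k_0\xi\longmapsto\frac{d}{dt}\Big|_{t=0}j^k_0(\varphi\circ\exp t\xi).
\]
This defines the canonical $J^k$-valued $1$-form $\theta^k$ on $F^{k+1}$.
It is $\Diff(M)$-invariant and $\D^{k+1}$-equivariant, and it satisfies the structure equation \cite{Kobayashi}
\begin{equation}\label{structure}
d\theta^{k-1}(v,w)=-[\theta^k(v),\theta^k(w)],
\end{equation}
where the bracket maps $J^k\times J^k$ to $J^{k-1}$.

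The subspace $L^k=\theta^k(T_uP^{k+1})\subset J^k$ has dimension $\dim P^k$.
By Lemma \ref{constant}, applied to a Grassmannian, it does not depend on $u\in P^{k+1}$.
The maps $L^{k+1}\to L^k$ are onto, and $[L^k,L^k]\subset L^{k-1}$ by (\ref{structure}).
Thus
\[
L=\varprojlim L^k
\]
is a closed subalgebra of $W_n$.
It is \textit{transitive}, that is, $L^0=\R^n$.
Let $L_0\subset L$ be the subalgebra of fields vanishing at $0$.
Its image in $J^k$ is the Lie algebra of $G^k$.

\begin{lem}\label{maximal}
$L_0$ is a maximal subalgebra of $L$.
\end{lem}
\begin{proof}
Let $L_0\subset L'\subset L$ be a subalgebra, and $E\subset\R^n$ its space of values at $0$.
A vector $v$ tangent to $P^2$ has $\theta^0(v)\in E$ exactly when $\theta^1(v)$ lies in the image of $L'$.
By (\ref{structure}) these vectors form an involutive distribution.
It contains the tangent spaces of the connected fibers of $P^2\to M$.
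So it descends to a virtually invariant foliation of $M$ of dimension $\dim E$, and Lemma \ref{primitive} applies.
\end{proof}

\subsection{Cartan's classification}
We use the real form of Cartan's classification of the infinite primitive Lie algebras \cite{Shnider,MT}, together with the fact that a transitive Lie algebra has a unique realization by formal vector fields up to a change of coordinates \cite{GS}.
We need only the following consequence.

\begin{thm}[\cite{Shnider,MT,GS}]\label{cartan}
Let $L\subset W_n$ be a closed, transitive, infinite-dimensional subalgebra in which $L_0$ is maximal.
After a formal change of coordinates, one of the following holds.
\begin{itemize}
\item[\textup{(a)}] $L=W_n$.
\item[\textup{(b)}] $n$ is odd, and $L$ is the algebra of all formal fields preserving the standard contact structure.
\item[\textup{(c)}] Every element of $L$ has constant divergence.
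\item[\textup{(d)}] $n$ is even, and $L$ consists of formal holomorphic fields on $\mathbb{C}^{n/2}$.
\end{itemize}
\end{thm}

Case (c) includes the algebras which preserve a volume form or a symplectic form, exactly or up to a constant factor.
Case (d) includes all the complex types.
A formal change of coordinates amounts to a right translation of the bundles $P^k$.
So, if our algebra $L$ is infinite-dimensional, we may assume that it has one of these four forms.

\section{Rigidity of the actions}\label{rig}
In this section we derive the results of the introduction from two propositions.
Their proofs occupy Sections \ref{sym} and \ref{cont}.

\begin{prop}\label{propsym}
If $\Gamma$ has symmetric multipliers, then $L$ is of neither type \textup{(a)} nor type \textup{(b)}.
\end{prop}

\begin{prop}\label{propcont}
If $M$ has a virtually invariant smooth contact structure, then $\Gamma$ has symmetric multipliers.
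\end{prop}

The remaining possibilities for $L$ can be treated directly.

\begin{lem}\label{others}
If $L$ is of neither type \textup{(a)} nor type \textup{(b)}, then $\Gamma$ is standard.
\end{lem}
\begin{proof}
Suppose first that $\dim L<\infty$, and choose $k$ such that $L\to L^{k-1}$ is injective.
Then $\dim P^{k+1}=\dim L$, and by (\ref{structure}) the form $\theta^k$ is a flat Cartan connection on $P^{k+1}$ with values in $L^k\cong L$.
Its infinitesimal automorphisms are the parallel sections of the flat bundle $P^{k+1}\times_{G^{k+1}}L$.
Since $M$ is simply connected, they project to a finite-dimensional Lie algebra of vector fields spanning every tangent space.
This algebra is virtually invariant, so Proposition \ref{criterion} applies.

Otherwise $L$ is of type (c) or (d), by Lemma \ref{maximal} and Theorem \ref{cartan}.
Let $c$ be the Jacobian cocycle of a density $\mu$.

In case (c), $G^2$ fixes the $1$-jet of the Euclidean density modulo constant factors.
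So $P^2$ determines at each $x$ the $1$-jet of a density $e^v\mu$ modulo constant factors, and $\eta_x=dv_x$ is a smooth $1$-form on $M$.
On a subgroup of finite index we have $g^*\eta+dc(g,\cdot)=\eta$.
Letting $g^{-1}\to y$ and using Lemma \ref{contraction}, we get $df_y=\eta$ for all $y$.
This contradicts Lemma \ref{unbounded}.

In case (d), $P^1$ defines a virtually invariant almost complex structure.
On $P^2$, equation (\ref{structure}) reads $d\theta^0=\omega\wedge\theta^0$, where $\theta^0$ takes values in $\mathbb{C}^{n/2}$ and $\omega$ in complex matrices.
By the Newlander--Nirenberg theorem, $M$ is a complex manifold.
If $n=2$, it is the Riemann sphere, and Proposition \ref{criterion} applies to its holomorphic vector fields.
Suppose $n\geq4$, and let $\varrho$ be the Ricci form of $\mu$.
For holomorphic $g$ we have $i\partial\bar\partial c(g,\cdot)=\varrho-g^*\varrho$, so $i\partial\bar\partial f_y=\varrho$ for all $y$.
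Hence, for the function $u$ of Lemma \ref{unbounded}, the form $\partial u$ is holomorphic on a punctured neighborhood of $\gamma^+$.
It extends across $\gamma^+$ by Hartogs's theorem.
So $u$ is bounded near $\gamma^+$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} from Propositions \ref{propsym} and \ref{propcont}]
The group $\Isom(X)$ preserves a conformal structure on $\partial X$ in the real case, and the horizontal distribution in the other cases.
The moduli of the eigenvalues of a loxodromic isometry at its two fixed points are reciprocal.
So (i) implies (ii) and (iii).
By Proposition \ref{propsym} and Lemma \ref{others}, (iii) implies (i).

Assume (ii).
By Lemma \ref{constant} the invariant structure is constant on some $P^k$.
If $L=W_n$, then $P^k$ is a component of $F^k$, and the structure is trivial.
So $L$ is not of type (a).
Suppose that $L$ is of type (b), and let $\alpha_0$ be the standard contact form.
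Then $P^1$ defines a virtually invariant hyperplane field on $M$.
For contact fields $\xi,\xi'$ whose values at $0$ lie in $\ker\alpha_0$, we have $\alpha_0([\xi,\xi'])=\pm d\alpha_0(\xi,\xi')$ at $0$.
So (\ref{structure}) shows that the hyperplane field is a contact structure.
Propositions \ref{propcont} and \ref{propsym} now give a contradiction.
Thus $\Gamma$ is standard by Lemma \ref{others}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cordist}]
By Theorem \ref{main} we may assume $M=\partial X$ and $\Gamma\subset\Isom(X)$.
Let $G=KAN$ be the identity component of $\Isom(X)$ and $o\in\partial X$ the point fixed by $AN$.
The map $g\mapsto(Dg_o)^{-1}E_{go}$ is a continuous $A$-equivariant map from $(\Gamma\cap G)\backslash G$ to a Grassmannian of $T_oM$.
There the recurrent points of $A$ are fixed.
By Poincar\'e recurrence and the ergodicity of $A$ (Moore's theorem, see \cite{Zimmer}), the map is constant.
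So $E$ is $G$-invariant.
In the real case there is no $G$-invariant distribution other than $0$ and $TM$.
In the complex, quaternionic and Cayley cases the only other one is the horizontal distribution, of codimension $1$, $3$ and $7$ respectively.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corconj}]
By Lemma \ref{holder} and Theorem \ref{main}, a diffeomorphism $h':M\to\partial X'$ conjugates $h\Gamma h^{-1}$ to a cocompact lattice of $\Isom(X')$.
By Mostow rigidity, $h'\circ h$ is the boundary map of a homothety $X\to X'$, and so it is a diffeomorphism.
\end{proof}

\section{Actions with symmetric multipliers}\label{sym}
In this section we prove Proposition \ref{propsym}.
Assume that $\Gamma$ has symmetric multipliers, and let $c$ be the Jacobian cocycle of $\mu$.

\subsection{Smoothness of the cross ratio}
For $\{x,x'\}\cap\{y,y'\}=\emptyset$ put
\[
[x,x';y,y']=f_y(x)-f_y(x')-f_{y'}(x)+f_{y'}(x').
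\]

\begin{lem}\label{cross}
The function $[x,x';y,y']$ is $C^\infty$.
\end{lem}
\begin{proof}
Put $\tau(\gamma)=c(\gamma,\gamma^+)$.
The hypothesis says that $\tau(\gamma^{-1})=\tau(\gamma)$.
Let $g,h$ be elements of infinite order with four distinct fixed points.
For large $k$ the element $g^kh^k$ has infinite order, and its attracting point $z_k$ satisfies $z_k\to g^+$ and $h^kz_k\to h^+$.
We have
\begin{multline*}
\tau(g^kh^k)-\tau(g^k)-\tau(h^k)\\
=\bigl(c(h^k,z_k)-c(h^k,h^+)\bigr)+\bigl(c(g^k,h^kz_k)-c(g^k,g^+)\bigr),
\end{multline*}
and this converges to $[g^+,h^+;h^-,g^-]$ by Proposition \ref{potential}.
Replacing $(g,h)$ by $(h^{-1},g^{-1})$ does not change the left side.
By density and continuity,
\[
[x,x';y,y']=[y,y';x,x'].
\]
All derivatives in $(x,x')$ are continuous functions of the four variables.
By the symmetry, so are all derivatives in $(y,y')$.
Regularity for the elliptic operators $\Delta_{x,x'}^k+\Delta_{y,y'}^k$, $k\geq1$, shows that the function is smooth.
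\end{proof}

\subsection{Polynomial relations among jets}
Let $A$ be the space of $2$-jets at $0\in\R^n$ of positive densities, modulo constant factors.
Taking logarithms makes $A$ an affine space of dimension $n+n(n+1)/2>n$, on which $\D^3$ acts algebraically by affine maps.
Let $A_x$ be the corresponding space at $x\in M$, and define
\[
\Phi_x:M\setminus\{x\}\to A_x,\qquad\Phi_x(y)=j^2_x(e^{f_y}\mu).
\]
This map is smooth by Lemma \ref{cross}.
By Proposition \ref{potential}(iii), $\Phi_{gx}(gy)=g_*\Phi_x(y)$.
Let $I_x^d$ be the space of polynomials of degree at most $d$ on $A_x$ which vanish on the image of $\Phi_x$.

\begin{lem}\label{relations}
The spaces $I^d_x$ form a smooth $\Gamma$-invariant vector bundle over $M$, which is nonzero for large $d$.
\end{lem}
\begin{proof}
Given $x_0$, choose points $y_1,\dots,y_r$ such that the evaluations at $\Phi_{x_0}(y_i)$ are independent and cut out $I^d_{x_0}$.
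The evaluations at $\Phi_x(y_i)$ depend smoothly on $x$ and remain independent near $x_0$.
So the invariant function $\dim I^d_x$ is upper semicontinuous, and by minimality it is constant.
The same evaluations then cut out $I^d_x$ near $x_0$, which proves smoothness.

Let $\gamma$ have infinite order and take $x=\gamma^-$.
Then $\gamma$ acts on $A_x$ by an affine map $T$, and $\Phi_x\circ\gamma=T\circ\Phi_x$.
Choose $a>0$, independent of $d$, such that $\|q\circ T^{-j}\|=O(e^{adj})$ for each polynomial $q$ of degree at most $d$.
Choose $b>0$ such that the distance from $\gamma^jy$ to $\gamma^+$ is $O(e^{-bj})$ for each $y\neq x$.
Put $N=\lfloor ad/b\rfloor+1$.

Let $U$ be the space of polynomials $q$ of degree at most $d$ such that $q\circ\Phi_x$ vanishes to order at least $N$ at $\gamma^+$.
It is finite-dimensional and $T$-invariant.
So for $q\in U$ and $y\neq x$,
\[
q(\Phi_x(y))=(q\circ T^{-j})(\Phi_x(\gamma^jy))=O(e^{adj-bNj})\longrightarrow0.
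\]
Thus $U\subset I^d_x$.
The codimension of $U$ is at most $N^n=O(d^n)$, while the dimension of the space of polynomials grows like $d^{\dim A}$.
Hence $I^d_x\neq0$ for large $d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propsym}]
For large $d$, the bundle $I^d$ is an invariant geometric structure with values in a Grassmannian of polynomials on $A$.
By Lemma \ref{constant} it is constant on $P^3$.
The common zero set of its value is a nonempty, proper, $G^3$-invariant algebraic subset of $A$.
It remains to show that in cases (a) and (b) every orbit of $G^3$ in $A$ is open.

It suffices to show that, for any smooth positive density near $0$, every function $w$ with $w(0)=0$ is the divergence of a field whose Taylor series lies in $L_0$.
This is clear in case (a).
In case (b), with $n=2m+1$, write the density as $|\alpha\wedge(d\alpha)^m|$ for a form $\alpha$ defining the standard contact structure.
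Take Darboux coordinates for $\alpha$ centered at $0$, with Reeb field $\partial_z$.
The function $\int_0^zw\,dz$ vanishes to second order at $0$.
The contact field with this Hamiltonian therefore vanishes at $0$, and its divergence is $(m+1)w$.
\end{proof}

\section{Multipliers of contact actions}\label{cont}
In this section we prove Proposition \ref{propcont}.
Let $n=2m+1$, and let $H$ be a virtually invariant contact structure.
Since $M$ is simply connected, $H=\ker\alpha$ for a global $1$-form $\alpha$.
Symmetry of the multipliers can be checked on a subgroup of finite index, so we may assume that
\[
g^*\alpha=e^{c(g,\cdot)}\alpha\qquad(g\in\Gamma).
\]
Then $c$ is a smooth cocycle, and $(m+1)c$ is the Jacobian cocycle of $\alpha\wedge(d\alpha)^m$.
In this section $f_y$ is the function associated with $c$ by Proposition \ref{potential}.

\subsection{Construction of chains}
For $x\neq y$, consider the contact form
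\[
\alpha_{x,y}=e^{f_y-f_y(x)}\alpha
\]
on $M\setminus\{y\}$.
Let $Z_{x,y}$ be its Reeb field and $o_{x,y}(t)$ the orbit with $o_{x,y}(0)=x$.
These depend continuously on $(x,y)$.
For a standard action, $o_{x,y}$ parametrizes the chain through $x$ and $y$.

Put $\lambda=e^{c(g,x)}$.
Proposition \ref{potential}(iii) gives $g^*\alpha_{gx,gy}=\lambda\alpha_{x,y}$, and hence
\begin{equation}\label{zoom}
g_*Z_{x,y}=\lambda Z_{gx,gy},\qquad g\,o_{x,y}(t)=o_{gx,gy}(\lambda t).
\end{equation}
We now fix $x$, and write $\alpha_y,Z_y,o_y$ for $\alpha_{x,y},Z_{x,y},o_{x,y}$.

\begin{lem}\label{escape}
The orbit $o_y(t)$ is defined for all $t$.
As $t\to+\infty$ it converges to $y$, uniformly for $y$ in a compact subset of $M\setminus\{x\}$.
\end{lem}
\begin{proof}
Let $r_0$ be as in Lemma \ref{shadow}.
By compactness there is $t_0>0$ such that, whenever $d(x',y')\geq r_0$, the orbit $o_{x',y'}$ is defined on $[-t_0,t_0]$ and satisfies $d(o_{x',y'}(t),x')\gtrsim|t|$ there.

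Let $(g_N^{-1})_{N\geq0}$ be a geodesic ray from $1$ to $y$, and put $\lambda_N=e^{c(g_N,x)}$.
By Lemmas \ref{shadow} and \ref{contraction}, $d(g_Nx,g_Ny)\geq r_0$ for large $N$, and $\lambda_N\to0$.
By (\ref{zoom}), $o_y$ is defined for $|t|\leq t_0/\lambda_N$, hence for all $t$.

The ratios $\lambda_{N+1}/\lambda_N$ have a uniform lower bound $\nu>0$.
For large $t$, let $N$ be the first index with $\lambda_Nt\leq t_0$.
Then $\lambda_Nt\geq\nu t_0$, and $N\to\infty$ uniformly as $t\to\infty$.
By (\ref{zoom}), the distance between $g_No_y(t)$ and $g_Nx$ is bounded below.
For any small $r>0$, the image of $\{z\mid d(z,y)\geq r\}$ under $g_N$ contains $g_Nx$, and its diameter tends to $0$ uniformly.
So $d(o_y(t),y)<r$ for large $t$.
\end{proof}

Thus we obtain a continuous map $\Psi:(M\setminus\{x\})\times[0,\infty)\to M$ by
\[
\Psi(y,a)=o_y(1/a)\quad(a>0),\qquad\Psi(y,0)=y.
\]
We will show that each half orbit is an initial segment of another one, up to a projective change of parameter.

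\begin{prop}\label{closing}
For every $w\neq x$ there are $y\neq x$ and $a_0>0$ such that $\Psi(w,s)=\Psi(y,a_0+s)$ for all $s\geq0$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{propcont} from Proposition \ref{closing}]
Take $x=\gamma^+$ and $w=\gamma^-$, and put $\lambda=e^{c(\gamma,\gamma^+)}$.
By (\ref{zoom}),
\[
\gamma\Psi(w,s)=\Psi(w,s/\lambda).
\]
By Proposition \ref{closing}, $\Psi(w,s)=o_y(1/(a_0+s))$ is smooth up to $s=0$, and its velocity $v\in T_wM$ there is transverse to $H$.
Then $D\gamma_w(v)=v/\lambda$, so $c(\gamma,\gamma^-)=-c(\gamma,\gamma^+)$.
Multiplying by $m+1$ gives the symmetry of the multipliers.
\end{proof}

\subsection{Variation of chains}
Let $Z$ be the Reeb field of $\alpha$.
We split the covector $df_y(x)$ into
\[
V(y)=df_y(x)|_{H_x}\in H_x^*,\qquad b(y)=\tfrac12\,df_y(Z(x))\in\R.
\]
Fix a compact set $B\subset M\setminus\{x\}$.
Let $\Gamma_N$ be the set of $g$ with $|g|=N$ and $S(g)\cap B\neq\emptyset$.
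For $g\in\Gamma_N$ put
\[
\lambda_g=e^{c(g,x)},\qquad\epsilon_g=\lambda_ge^{-\kappa N}.
\]

\begin{lem}\label{variation}
Let $I\subset(0,\infty)$ be a compact interval.
For large $N$ the following hold, with constants independent of $N$ and of $g\in\Gamma_N$.
\begin{enumerate}
\item $\sum_{g\in\Gamma_N}\lambda_g^{m+1}\lesssim1$.
\item $V(S(g)\cap B)$ is covered by $O(\lambda_g^m\epsilon_g^{-2m})$ balls of radius $\epsilon_g$.
\item For $y,y'\in S(g)\cap B$ and $a,a'\in I$,
\[
d\bigl(\Psi(y,a),\Psi(y',a')\bigr)\lesssim|V(y)-V(y')|+|a+b(y)-a'-b(y')|+\epsilon_g.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Put $T=1+1/\min I$.
Choose $r>0$ with $d(o_y(t),y)\geq3r$ for $y\in B$ and $0\leq t\leq T$.
Let $y,y'\in S(g)\cap B$ and $\Omega=\{z\mid d(z,y)\geq r\}$, and write $\lambda,\epsilon$ for $\lambda_g,\epsilon_g$.
By Lemma \ref{shadow}, for large $N$ we have $d(y,y')<r/2$ and $\Omega\subset K_R(g)$ with $R$ fixed.
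Moreover $g\Omega\subset B(gx,r_0/2)$, and both $gy$ and $gy'$ are at distance at least $r_0$ from $gx$.
In particular
\[
\|Dg\|\lesssim e^{-\kappa N}\text{ on }\Omega,\qquad\lambda\lesssim e^{-\kappa N},\qquad\lambda^2\lesssim\epsilon.
\]

(i) The ball $B(x,r)$ lies in $K_R(g)$.
By Proposition \ref{potential}(i), the volume of $gB(x,r)$ is comparable to $\lambda^{m+1}$.
By Lemma \ref{shadow}(ii), these images have bounded multiplicity.

(ii) Define $h$ and $\tilde h$ by $\alpha_{y'}=e^h\alpha_y$ and $\alpha_{gx,gy'}=e^{\tilde h}\alpha_{gx,gy}$.
Then $h=\tilde h\circ g$ and $h(x)=0$.
On $B(gx,r_0/2)$, the function $\tilde h$ and the field $\tilde Z=Z_{gx,gy}$ are uniformly bounded together with their derivatives of each order.
Put $Q=Dg_x|_{H_x}$.
Then
\[
V(y')-V(y)=dh_x|_{H_x}=d\tilde h_{gx}\circ Q.
\]
The map $Q$ multiplies the symplectic form $d\alpha|_H$ by $\lambda$.
So $|\det Q|\lesssim\lambda^m$ and $\|Q^{-1}\|\lesssim\|Q\|/\lambda\lesssim1/\lambda$.
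Thus $V(S(g)\cap B)$ lies in a $2m$-dimensional ellipsoid of volume $O(\lambda^m)$, all of whose axes are $\gtrsim\lambda\geq\epsilon$.

(iii) Put $\delta=|V(y')-V(y)|+\epsilon$, which tends to $0$ as $N\to\infty$.
By (\ref{zoom}), $Z_yh=\lambda\,(\tilde Z\tilde h)\circ g$.
Hence, on $\Omega$,
\begin{equation}\label{key}
|Z_yh|\lesssim\lambda,\qquad|d(Z_yh)|\lesssim\lambda\|Dg\|\lesssim\epsilon.
\end{equation}
Put $\beta=\frac12Z_yh(x)=O(\lambda)$.
Since $Z_y(x)-Z(x)$ is a bounded vector of $H_x$,
\begin{equation}\label{beta}
\beta=b(y')-b(y)+O(\delta).
\end{equation}
Let $\varphi_t$ be the local flow of $Z_y$.
Near $x$ we have
\[
h\circ\varphi_t-h=\int_0^t(Z_yh)\circ\varphi_s\,ds\qquad(0\leq t\leq T).
\]
We evaluate this identity and its differential at $x$, and use (\ref{key}).
The derivative $(D\varphi_t)_x$ is bounded, has bounded inverse, and maps $H_x$ onto $H_{o_y(t)}$.
We obtain
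\begin{equation}\label{along}
h(o_y(t))=2\beta t+O(\epsilon),\qquad dh|_{H_{o_y(t)}}=O(\delta).
\end{equation}

The Reeb field of $e^h\alpha_y$ is $Z_{y'}=e^{-h}(Z_y+\xi)$, where $\xi\in H$ is determined by $d\alpha_y(\xi,\cdot)=dh$ on $H$.
By (\ref{along}), $\xi=O(\delta)$ along $o_y$.
Consider
\[
p(t)=o_y\Bigl(\frac{t}{1+\beta t}\Bigr)\qquad(0\leq t\leq T-1).
\]
Using $\beta^2=O(\epsilon)$, we find
\begin{align*}
\dot p(t)&=(1+\beta t)^{-2}Z_y(p(t))=(1-2\beta t)Z_y(p(t))+O(\epsilon),\\
Z_{y'}(p(t))&=(1-2\beta t)Z_y(p(t))+O(\delta).
\end{align*}
The field $Z_{y'}$ is uniformly Lipschitz on $\Omega$, which contains the $r$-neighborhood of $p$, and $p(0)=x$.
Gronwall's inequality gives $d(o_{y'}(t),p(t))\lesssim\delta$.
For $t=1/a'$ this reads
\[
d\bigl(\Psi(y',a'),\Psi(y,a'+\beta)\bigr)\lesssim\delta.
\]
Since $\Psi(y,\cdot)$ is uniformly Lipschitz on $[1/T,\infty)$, the claim follows from (\ref{beta}).
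\end{proof}

\begin{lem}\label{null}
For each $s>0$, the set
\[
Y_s=\{(\Psi(y,a),\Psi(y,a+s))\mid y\in B,\ a>0\}\subset M\times M
\]
has $(n+1)$-dimensional Hausdorff measure zero.
\end{lem}
\begin{proof}
We may restrict $a$ to a compact interval $I_0\subset(0,\infty)$.
Apply Lemma \ref{variation} to an interval containing $I_0$ and $I_0+s$.
For $g\in\Gamma_N$, divide $(S(g)\cap B)\times I_0$ into pieces on which both $V(y)$ and $a+b(y)$ vary by $O(\epsilon_g)$.
By (ii), and since $b$ is bounded on $B$, we need $O(\lambda_g^m\epsilon_g^{-2m-1})$ pieces.
By (iii), the image of each piece in $M\times M$ has diameter $O(\epsilon_g)$.
As $n+1=2m+2$, the sum of the $(n+1)$-th powers of these diameters is at most a constant times
\[
\sum_{g\in\Gamma_N}\lambda_g^m\epsilon_g=e^{-\kappa N}\sum_{g\in\Gamma_N}\lambda_g^{m+1}.
\]
By (i), this tends to $0$ as $N\to\infty$.
\end{proof}

\subsection{Coincidence of chains}
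We use two classical results.
The first is the continuation theorem of Leray--Schauder \cite{LS}.
Let $B\subset\R^n$ be a closed ball, and $\Psi:B\times[0,a_0]\to\R^n$ a continuous map with $\Psi(\cdot,0)=\mathrm{id}$.
If $z\in B$ is not in $\Psi(\partial B\times[0,a_0])$, then $\Psi^{-1}(z)$ contains a connected set meeting both $B\times\{0\}$ and $B\times\{a_0\}$.

The second is a consequence of Eilenberg's inequality \cite[2.10.25]{Federer}.
If $Y\subset M\times M$ has $(n+1)$-dimensional Hausdorff measure zero, then for almost every $z\in M$ the slice $\{z'\mid(z,z')\in Y\}$ has $1$-dimensional Hausdorff measure zero.

\begin{proof}[Proof of Proposition \ref{closing}]
Identify a neighborhood of $w$ in $M\setminus\{x\}$ with $\R^n$, so that $w=0$, and let $B$ be the closed ball of radius $2$.
By Lemma \ref{escape} there is $a_0>0$ such that $\Psi$ maps $B\times[0,a_0]$ into this chart and $|\Psi(y,a)-y|<1$ there.
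For $|z|<1$, the continuation theorem gives a connected set $\mathcal C_z\subset B\times[0,a_0]$ on which $\Psi=z$, and which contains $(z,0)$ and some point $(y_z,a_0)$.
Note that $(z,0)$ is its only point with $a=0$.

By Lemma \ref{null}, for almost every $z$ the slice of $Y_s$ over $z$ has $1$-dimensional measure zero for all rational $s>0$.
Take such a $z$.
The image of $\mathcal C_z$ under $(y,a)\mapsto\Psi(y,a+s)$ is connected, and it lies in the union of this slice and the point $\Psi(z,s)$.
A connected set of $1$-dimensional measure zero is a point.
Therefore
\[
\Psi(z,s)=\Psi(y_z,a_0+s)
\]
for rational $s>0$, and by continuity for all $s\geq0$.
Finally, let $z\to w$ through such points, and let $y\in B$ be a limit point of $y_z$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}
\bibitem{Asaoka} M.~Asaoka, Rigidity of certain solvable actions on the sphere, Geom. Topol. 16 (2012), 1835--1857.
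\bibitem{Asaoka2} M.~Asaoka, Local rigidity of homogeneous actions of parabolic subgroups of rank-one Lie groups, arXiv:1101.3613.
\bibitem{BFL} Y.~Benoist, P.~Foulon and F.~Labourie, Flots d'Anosov \`a distributions stable et instable diff\'erentiables, J. Amer. Math. Soc. 5 (1992), 33--74.
\bibitem{BK} M.~Bonk and B.~Kleiner, Rigidity for quasi-M\"obius group actions, J. Differential Geom. 61 (2002), 81--106.
\bibitem{Bowditch} B.~Bowditch, A topological characterisation of hyperbolic groups, J. Amer. Math. Soc. 11 (1998), 643--667.
\bibitem{BRHW} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, Boundary actions by higher-rank lattices: classification and embedding in low dimensions, local rigidity, smooth factors, arXiv:2405.16202.
\bibitem{Federer} H.~Federer, \textit{Geometric Measure Theory}, Springer, 1969.
\bibitem{Ghys} \'E.~Ghys, Rigidit\'e diff\'erentiable des groupes fuchsiens, Publ. Math. IH\'ES 78 (1993), 163--185.
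\bibitem{GH} \'E.~Ghys and P.~de la Harpe (eds.), \textit{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.
\bibitem{GromovHyp} M.~Gromov, Hyperbolic groups, in \textit{Essays in Group Theory}, Springer, 1987, 75--263.
\bibitem{Gromov} M.~Gromov, Rigid transformations groups, in \textit{G\'eom\'etrie diff\'erentielle (Paris, 1986)}, Hermann, 1988, 65--139.
\bibitem{GS} V.~Guillemin and S.~Sternberg, An algebraic model of transitive differential geometry, Bull. Amer. Math. Soc. 70 (1964), 16--47.
\bibitem{Kanai} M.~Kanai, A remark on local rigidity of conformal actions on the sphere, Math. Res. Lett. 6 (1999), 675--680.
\bibitem{KS} A.~Katok and R.~Spatzier, Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions, Proc. Steklov Inst. Math. 216 (1997), 287--314.
\bibitem{Kobayashi} S.~Kobayashi, Canonical forms on frame bundles of higher order contact, Proc. Sympos. Pure Math. 3, Amer. Math. Soc., 1961, 186--193.
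\bibitem{LS} J.~Leray and J.~Schauder, Topologie et \'equations fonctionnelles, Ann. Sci. \'Ecole Norm. Sup. 51 (1934), 45--78.
\bibitem{Monclair} D.~Monclair, Differentiable conjugacy for groups of area preserving circle diffeomorphisms, arXiv:1402.0424.
\bibitem{MT} T.~Morimoto and N.~Tanaka, The classification of the real primitive infinite Lie algebras, J. Math. Kyoto Univ. 10 (1970), 207--243.
\bibitem{Mostow} G.~D.~Mostow, \textit{Strong Rigidity of Locally Symmetric Spaces}, Princeton Univ. Press, 1973.
\bibitem{Okada} M.~Okada, Local rigidity of certain actions of nilpotent-by-cyclic groups on the sphere, J. Math. Sci. Univ. Tokyo 26 (2019), 15--53.
\bibitem{Okada2} M.~Okada, Local rigidity of certain actions of solvable groups on the boundaries of rank one symmetric spaces, arXiv:1904.12140.
\bibitem{OpenAI} OpenAI, Entropy equality and local symmetry in negative curvature, preprint, 2026, github.com/openai/math.
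\bibitem{Otal} J.-P.~Otal, Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative, Rev. Mat. Iberoamericana 8 (1992), 441--456.
\bibitem{Shnider} S.~Shnider, The classification of real primitive infinite Lie algebras, J. Differential Geom. 4 (1970), 81--89.
\bibitem{Sullivan} D.~Sullivan, Quasiconformal homeomorphisms and dynamics II, Acta Math. 155 (1985), 243--260.
\bibitem{Tukia} P.~Tukia, On quasiconformal groups, J. Analyse Math. 46 (1986), 318--346.
\bibitem{Yue} C.~Yue, Smooth rigidity of rank-1 lattice actions on the sphere at infinity, Math. Res. Lett. 2 (1995), 327--338.
\bibitem{Zimmer} R.~Zimmer, \textit{Ergodic Theory and Semisimple Groups}, Birkh\"auser, 1984.
\end{thebibliography}
\end{document}
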